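\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\def\mod{\operatorname{mod}}
\newcommand{\CM}{\operatorname{CM}}
\newcommand{\sCM}{\operatorname{\underline{CM}}}
\newcommand{\tridim}{\operatorname{tri.dim}}
\newcommand{\Db}{\mathsf{D}^{\mathrm{b}}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Nil}{\operatorname{Nil}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Spec}{\operatorname{Spec}}
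\newcommand{\Res}{\operatorname{Res}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\HC}{\operatorname{HC}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ca}{\operatorname{ca}}
\newcommand{\gen}[2]{\langle #1\rangle_{#2}}
\newcommand{\DB}{\underline{\Omega}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\TT}{\mathcal{T}}

\begin{document}
\title[Stable dimensions and the Hodge spectrum]{Stable dimensions of hypersurface singularities\\ and the Hodge spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a complex isolated hypersurface singularity in $n$ variables with minimal exponent $\alpha$. We prove that the Rouquier dimension of the stable category of maximal Cohen-Macaulay $R$-modules lies between $n-2\alpha-1$ and $n-2\alpha$. The same method describes the cohomology annihilator of $R$ by the microlocal $V$-filtration. It also shows that a complex Gorenstein isolated singularity of dimension $d\ge2$ is rational if and only if its stable category has dimension at most $d-2$.
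\end{abstract}
\maketitle

\section{Introduction}

Rouquier \cite{Rou} attached to a triangulated category $\TT$ a dimension $\tridim\TT$: the least number of cones with which one object generates all the others. For a Gorenstein local ring $R$, the dimension of the stable category $\sCM(R)$ of maximal Cohen-Macaulay modules is called the \emph{stable dimension} of $R$. It is a measure of how complicated the representation theory of the singularity is.

Aihara, Araya, Iyama, Takahashi and Yoshiwaki \cite{AAITY} raise two problems about such dimensions: to find their precise values, and to relate them to geometric invariants. We address both for isolated hypersurface singularities $R=\C[[x_1,\dots,x_n]]/(f)$. The basic known estimate, which is the one used in \cite[Section 5.3]{AAITY}, is
\begin{equation}\label{BFK}
\tridim\sCM(R)\le 2\,\ell\ell\bigl(R/(\partial f/\partial x_1,\dots,\partial f/\partial x_n)\bigr)-1,
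\end{equation}
where $\ell\ell$ is the Loewy length. It is due to Ballard, Favero and Katzarkov \cite{BFK}; see also \cite{DT}. Exact values are known in few cases, the main one being the simple singularities, which are the hypersurfaces of finite representation type \cite{BGS,Kno}.

The invariant that governs the answer comes from Hodge theory. The \emph{minimal exponent} $\alpha_f$ is the smallest number in the Hodge spectrum of $f$. Equivalently, it is the smallest root of $b_f(-s)/(1-s)$, where $b_f$ is the local Bernstein-Sato polynomial. The spectrum is symmetric about $n/2$, so its width is $n-2\alpha_f$. Here is our first main result.

\begin{theorem}\label{main1}
Let $R=\C[[x_1,\dots,x_n]]/(f)$, where $f\in(x_1,\dots,x_n)^2$ has an isolated critical point. Then
\[n-2\alpha_f-1\le\tridim\sCM(R)\le n-2\alpha_f.\]
If $2\alpha_f$ is not an integer, or if $\alpha_f\le1$, then $\tridim\sCM(R)=\lfloor n-2\alpha_f\rfloor$.
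\end{theorem}

\noindent
For a form of degree $e$ with $e\nmid 2n$ the stable dimension is thus $\lfloor n-2n/e\rfloor$, whereas \eqref{BFK} gives the bound $2n(e-2)+1$. When $2\alpha_f$ is an integer greater than $2$ the theorem leaves two possible values, and we do not decide between them. If $f$ is quasi-homogeneous, then $n-2\alpha_f$ is the fractional Calabi-Yau dimension of the graded stable category. So the theorem may be read as a counterpart, for singularities with no grading, of Orlov's dimension conjecture \cite{Orl} and of the comparison of dimensions studied in \cite{EL}.

Theorem \ref{main1} follows from a finer statement. For $r\ge0$ let
\[\fa_r(R)\]
be the set of $g\in R$ for which there is an object $G$ of $\sCM(R)$ such that multiplication by $g$ on every object factors through an object of $\gen{G}{r}$. These ideals increase with $r$, and $\fa_{r+1}(R)=R$ exactly when the stable dimension is at most $r$. We show that they follow Saito's microlocal $V$-filtration $\tV^\bullet$, a decreasing filtration by ideals recalled in Section \ref{section:V}. Let $J$ be the ideal generated by the elements $\delta(f)$, where $\delta$ runs through \emph{all} derivations of the ring $\C[x_1,\dots,x_n]$, including those that are not $\C$-linear. If the coefficients of $f$ are algebraic numbers, this is the Jacobian ideal.

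\begin{theorem}\label{main2}
Let $f\in(x_1,\dots,x_n)^2$ be a complex polynomial with an isolated critical point at the origin, and let $R$ be the local ring of $\{f=0\}$ at the origin. For every $r\ge0$ there are inclusions of ideals of $R$
\[J+\tV^{>(n-r)/2}\subseteq\fa_r(R)\subseteq J+\tV^{(n-r)/2}.\]
\end{theorem}

\noindent
The ideal $\fa_0(R)$ is the annihilator of $\sCM(R)$, that is, the \emph{cohomology annihilator} $\ca(R)$ of Iyengar and Takahashi \cite{IT}. Esentepe \cite{Ese} showed that for a reduced complete Gorenstein curve singularity it is the conductor, and this also covers suspensions of plane curves. To our knowledge, no formula for general hypersurfaces of higher dimension was known.

\begin{corollary}\label{main3}
One has $J+\tV^{>n/2}\subseteq\ca(R)\subseteq J+\tV^{n/2}$. Both inclusions are equalities if $n/2$ does not belong to the spectrum of $f$.
\end{corollary}

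One of the ideals $\fa_r(R)$ can be computed for all Gorenstein isolated singularities. This is our last main result.

\begin{theorem}\label{main4}
Let $R$ be the local ring of an isolated Gorenstein singular point on a complex variety of dimension $d\ge2$, and let $Y\to\Spec R$ be a resolution. Then
\[\fa_{d-1}(R)=\Ann_R\bigl(\omega_R/H^0(Y,\omega_Y)\bigr).\]
In particular, $R$ is a rational singularity if and only if $\tridim\sCM(R)\le d-2$.
\end{theorem}

\noindent
The formula extends Esentepe's, which is the case $d=1$. For $d=2$ the last assertion is the classical fact that the Gorenstein surface singularities of finite representation type are the rational double points \cite{Aus2,Her}.

Our proofs connect modules with differential forms through the algebraic $K$-theory of endomorphisms. The essential input is the computation of Bass' $NK$-groups by Corti\~nas, Haesemeyer, Schlichting, Walker and Weibel \cite{CHSW,CHWW,CHW}. For upper bounds we combine it with the fact, also used in \cite{AAITY}, that the functor category $\mod\CM(R)$ has finite global dimension. For lower bounds we produce modules by pro-descent in $K$-theory \cite{KST} and differentiate them along derivations of $\C$. The use of families to bound dimensions from below is due to Oppermann \cite{Opp}, and the use of differential forms to detect families goes back to Mumford \cite{Mum}; see also \cite{GG}. Hodge theory was applied to matrix factorizations in \cite{BW,BvS}, for their Chern characters.

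Section \ref{section:prelim} collects the facts we need on Hochschild homology and $K$-theory. Sections \ref{section:upper} and \ref{section:lower} contain the general upper and lower bounds. Section \ref{section:app} deduces the theorems above and gives examples.

\section{Preliminaries}\label{section:prelim}

For an object $G$ of a triangulated category, $\gen{G}{1}$ consists of the direct summands of finite direct sums of shifts of $G$, and $\gen{G}{r}$ consists of the direct summands of objects in the $r$-fold extension product $\gen{G}{1}*\cdots*\gen{G}{1}$. We put $\gen{G}{0}=0$. Thus $\tridim\TT\le r$ means that $\TT=\gen{G}{r+1}$ for some $G$.

\begin{definition}
Let $\TT$ be a triangulated category linear over a commutative ring $A$. We denote by $\fa_r(\TT)$ the set of $g\in A$ for which there is $G\in\TT$ such that $g\cdot1_M$ factors through an object of $\gen{G}{r}$ for all $M\in\TT$. For a Gorenstein local ring $R$ we write $\fa_r(R)=\fa_r(\sCM(R))$.
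\end{definition}

The following properties are immediate.

\begin{lemma}\label{basic}
The $\fa_r(\TT)$ form an increasing sequence of ideals, and $\fa_{r+1}(\TT)=A$ if and only if $\tridim\TT\le r$. If $\Phi:\TT\to\TT'$ is an $A$-linear triangle functor and every object of $\TT'$ is a summand of an object in its image, then $\fa_r(\TT)\subseteq\fa_r(\TT')$.
\end{lemma}

We identify $\sCM(R)$ with $\Db(\mod R)/\Perf R$ as in \cite{Buc}.

\begin{notation}\label{setting}
Until the end of Section \ref{section:rational}, $(R,\m)$ is as in Theorem \ref{main4}. Put $X=\Spec R$ and $U=X\setminus\{\m\}$. Fix a resolution $\pi:Y\to X$ which is an isomorphism over $U$ and whose reduced closed fiber $E$ is a simple normal crossing divisor.

A \emph{field of definition} is a finitely generated subfield $k$ of $\C$ over which the variety, the point and the resolution are defined. For a field $K$ with $k\subseteq K\subseteq\C$ we write $R_K,X_K,U_K,Y_K,E_K$ for the corresponding objects over $K$. The local ring $R_K$ has residue field $K$, and $R_K\to R$ is faithfully flat. Any finite collection of elements and finitely generated modules of $R$ descends to $R_k$ if $k$ is large enough.

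\emph{Differential forms and Hochschild homology are taken over $\Q$}, except in the proof of Lemma \ref{hodge}. The bundle $\Omega^1_{Y_k}$ has rank $D=d+\operatorname{tr.deg}_{\Q}k$. As $R_k$ is Gorenstein, $H^0(U_k,\Omega^D)$ is a free $R_k$-module of rank one. We denote a generator by $\omega$.
\end{notation}

All triangulated categories below carry their usual dg enhancements, and functors and natural transformations are taken at that level. The subscript $\m$, as in $\Perf_\m R$, indicates the objects supported at $\m$. Signs will play no role, and \emph{identities in Hochschild homology are written up to sign}. We use the following standard facts; see \cite{Kel,Lod}.

\begin{enumerate}[(H1)]
\item A functor $\Phi:\CC\to\CC'$ with a natural transformation $a:\Phi\to\Phi[r]$ induces a map $(\Phi,a)_*:\HH_i(\CC)\to\HH_{i-r}(\CC')$. These maps are compatible with composition and with the connecting maps $\partial$ of localization sequences. If $\Phi$ is the identity, the map is the cap product $a\cap-$. An object $F$ of $\CC$ with a morphism $a:F\to F[r]$ gives a class $\ch(F,a)\in\HH_{-r}(\CC)$, and $\ch(F,ba)=\ch(F',ab)$ for graded morphisms $a$ from $F$ to $F'$ and $b$ from $F'$ to $F$.
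\item For a separated noetherian $\Q$-scheme $Z$ there is a natural multiplicative map $\HH_i(Z)\to\bigoplus_pH^{p-i}(Z,\Omega^p)$. It is an isomorphism if $Z$ is regular, and the same holds with supports. For $F\in\Perf Z$ the map $(F\otimes-,a)_*$ is multiplication by $\ch(F,a)$. The component of $\ch(F,a)$ in $H^r(Z,\mathcal O)$ is the trace of $a$.
\item A derivation $\delta$ of $\mathcal O_Z$ gives a natural transformation $\kappa_\delta:1\to[1]$ of the derived category, the Kodaira-Spencer map. Under (H2), the cap product with $\kappa_\delta$ is the contraction $\iota_\delta$. Indeed, both are obtained by pulling back along $1+\varepsilon\delta:\mathcal O_Z\to\mathcal O_Z[\varepsilon]$ and taking the coefficient of $d\varepsilon$. The same holds for graded derivations of commutative dg $\Q$-algebras.
\end{enumerate}

We define the \emph{residue} to be the composite
\[\Res:\HH_{i+1}(U_K)\xrightarrow{\partial}\HH_i(\Db_\m(\mod R_K))\longrightarrow\HH_i(K)=\Omega^i_K,\]
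where the second map is induced by the forgetful functor. It is linear over $\Omega^*_K$, and it commutes with $\iota_\delta$ for each derivation $\delta$ of $K$ over $k$. The next lemma is a form of Auslander's duality \cite{Aus1}.

\begin{lemma}\label{duality}
Let $\varphi:M\to M'$ be a nonzero morphism in $\sCM(R)$. Then there is $\psi\in\Ext^{d-1}_R(M',M)$ with $\Res\bigl(\omega\cdot\ch(M|_U,\psi\varphi)\bigr)\ne0$.
\end{lemma}

\begin{proof}
Put $I=\HH_{1-d}(U)=H^{d-1}(U,\mathcal O)=H^d_\m(R)$. This is the injective hull of the residue field. Write $(-)^\vee=\Hom_R(-,I)$ and $(-)^*=\Hom_R(-,R)$. For $C=\mathbf{R}\!\Hom_R(M',M)$ there is an exact sequence
\[\Ext^{d-1}_R(M',M)\to H^{d-1}(U,C)\to H^d_\m(C).\]
By local duality, the trace pairing identifies the middle term $H^d_\m(M'^*\otimes M)$ with $\Hom_R(M,M')^\vee$. The last term is $\Hom_R(M',H^d_\m(M))=(M^*\otimes M')^\vee$, and the last map is dual to the natural map $M^*\otimes M'\to\Hom_R(M,M')$. Hence $\Ext^{d-1}_R(M',M)$ maps onto $\underline{\Hom}_R(M,M')^\vee$. It follows that the classes $\ch(M|_U,\psi\varphi)$ form a nonzero submodule of $I$. So it is enough to see that $\Res(\omega\cdot-)$ does not vanish on the socle of $I$.

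Let $y=(y_1,\dots,y_d)$ be a system of parameters of $R_k$, viewed as a map $X_k\to\mathbb A^d_\Q$. The class of the Koszul complex of the coordinates lies in $\HH_0(\Perf_0\mathbb A^d_\Q)=H^d_0(\Omega^d)$ and is killed by the coordinates. It is therefore a rational multiple of $\partial[dy/y]$, where $[dy/y]$ is the \v Cech class of $dy_1\cdots dy_d/y_1\cdots y_d$. We pull this relation back to $X$. Since the Koszul complex of $y$ on $R$ has nonzero Euler characteristic, we get $\Res[dy/y]\ne0$.

Now take a nonzero form $\eta\in\Omega^{D-d}_k$. Then $\Res([dy/y]\wedge\eta)\ne0$, and $[dy/y]\wedge\eta=\omega z$ for some $z\in I$. Under local duality, the class $[dy/y]\in H^d_\m(\omega_R)$ is the linear form sending $h\in R$ to the trace of $h$ on $R/(y)$; see \cite{Lip2}. This form vanishes on $\m$, so $z$ lies in the socle.
\end{proof}

We turn to $K$-theory. For a $\Q$-linear category $\CC$, let $\Nil\CC=\CC\otimes\Perf_0\mathbb A^1_\Q$ be the category of objects equipped with a nilpotent endomorphism $z$. The functor $\Nil$ preserves localization sequences and filtered colimits. Let $\tK(\Nil\CC)$ be the fiber of the split map $K(\Nil\CC)\to K(\CC)$; it is a shift of Bass' $NK(\CC)$. The Dennis trace, followed by the map of (H1) for the forgetful functor and $z$, is a natural map
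\[\tr:\tK_i(\Nil\CC)\to\HH_i(\CC).\]
For $i=0$ it sends the class of $(F,a)$ to $\ch(F,a)$.

For a separated scheme $Z$ essentially of finite type over $\Q$, we denote by $\DB^p_Z$ the $p$-th Du Bois complex \cite{DB}. It computes the cdh cohomology of $\Omega^p$. There are triangles \cite{Ste}
\begin{gather}
\Omega^p_{Y_k}(\log E)(-E)\to\Omega^p_{Y_k}\to\DB^p_{E_k}\to,\label{triE}\\
\mathbf R\pi_*\Omega^p_{Y_k}(\log E)(-E)\to\DB^p_{X_k}\to\Omega^p_k\to.\label{triX}
\end{gather}
The following is the description of $NK$ in \cite{CHWW}. We indicate why it holds in the form we need.

\begin{proposition}\label{lifting}
Let $Z$ be as above and let $Z'\subseteq Z$ be closed. Every element in the kernel of
\[\HH_i(\Perf_{Z'}Z)\to\textstyle\bigoplus_pH^{p-i}_{Z'}(Z,\DB^p_Z)\]
belongs to the image of $\tr:\tK_i(\Nil\Perf_{Z'}Z)\to\HH_i(\Perf_{Z'}Z)$.
\end{proposition}

\begin{proof}
The fiber of the Chern character $K\to\HC^-$ satisfies cdh descent \cite[Theorem 4.6]{CHSW}, and the cdh sheafification of $NK$ is zero \cite{Hae}. Hence $\tK(\Nil\Perf Z)$ is the fiber of the map from $\widetilde{\HC}{}^-(\Nil\Perf Z)$ to its cdh sheafification.

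The reduced mixed complex of $\Perf_0\mathbb A^1_\Q$ has basis $z^{-w},z^{-w-1}dz$ $(w\ge1)$, with the de Rham differential as Connes' operator. It is therefore free. This gives a natural decomposition $\widetilde{\HC}{}^-(\Nil\Perf Z)\simeq\bigoplus_{w\ge1}\HH(Z)$, in which $\tr$ is induced by the projection to the summand $w=1$. The cdh sheafification of $\HH$ is $\bigoplus_p\mathbf R\Gamma(-,\DB^p)[p]$ by \cite[Theorem 2.2]{CHW}. Thus the fiber of $\HH(Z)\to\bigoplus_p\mathbf R\Gamma(Z,\DB^p)[p]$ is a natural summand of $\tK(\Nil\Perf Z)$, compatibly with the maps to $\HH(Z)$. Now take the fibers of the restriction maps to $Z\setminus Z'$.
\end{proof}

\section{Functor categories}\label{section:upper}

In this section we show that a differential form on $U$ which extends to the Du Bois complex yields a generator of the stable category.

Fix a field of definition $k$. Let $G\in\CM(R_k)$ have $R_k$ as a direct summand. Put $\Gamma=\End_{R_k}(G)$, and let $e\in\Gamma$ be the idempotent of that summand. We write $\Perf\Gamma$ for the category of perfect complexes of left $\Gamma$-modules. Since $G$ is a vector bundle on $U_k$, the functor $\Gamma e\otimes_{R_k}-:\Perf R_k\to\Perf\Gamma$ becomes an equivalence over $U_k$. In particular there is a localization sequence
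\begin{equation}\label{locGamma}
\Perf_\m\Gamma\to\Perf\Gamma\to\Perf U_k.
\end{equation}

\begin{definition}
A class in $\HH_i(U_k)$ is \emph{extendable} if, for each $p$, its component in $H^{p-i}(U_k,\Omega^p)$ is the restriction of a class in $H^{p-i}(X_k,\DB^p)$.
\end{definition}

\begin{proposition}\label{dies}
Let $i\ge0$ and let $c\in\HH_{i+1}(U_k)$ be extendable. Then there is a module $G$ as above such that $\partial c\in\HH_i(\Perf_\m R_k)$ maps to zero in $\HH_i(\Perf_\m\Gamma)$.
\end{proposition}

\begin{proof}
The image of $\partial c$ in $\bigoplus_pH^{p-i}_\m(X_k,\DB^p)$ is zero, because $c$ is extendable. Proposition \ref{lifting} gives $\nu\in\tK_i(\Nil\Perf_\m R_k)$ with $\tr\nu=\partial c$. We show that $\nu$ maps to zero in $\tK_i(\Nil\Perf_\m\Gamma)$ for some $G$.

Since $U_k$ is regular, $\tK(\Nil\Perf U_k)=0$. By \eqref{locGamma}, we have $\tK_i(\Nil\Perf_\m\Gamma)=\tK_i(\Nil\Perf\Gamma)$. The category $\Perf\Gamma$ is the opposite of the homotopy category $\mathsf K^{\rm b}(\add G)$. So, as $\add G$ increases, the filtered colimit $\CC$ of the categories $\Perf\Gamma$ is the opposite of $\mathsf K^{\rm b}(\CM(R_k))$.

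By Auslander-Buchweitz approximation, $\mod\CM(R_k)$ is an abelian category of global dimension at most $d$; see \cite{AB} and \cite[Section 5.1]{AAITY}. Hence
\[\mathsf K^{\rm b}(\CM(R_k))=\Db(\mod\CM(R_k)),\]
and $\CC$ has a bounded t-structure. It induces a bounded t-structure on $\Nil\CC$, whose heart consists of the objects in the heart of $\CC$ with a nilpotent endomorphism. Such an object is filtered by the kernels of the powers of its endomorphism, and the endomorphism is zero on the subquotients. Barwick's theorem of the heart \cite{Bar} and Quillen's d\'evissage \cite{Qui} now give $\tK_i(\Nil\CC)=0$ for $i\ge0$. As $K$-theory commutes with filtered colimits, $\nu$ vanishes at a finite stage.
\end{proof}

We can now prove the general upper bound. It will be applied with $v=1$ and, for hypersurfaces, with $v$ a power of the Eisenbud operator.

\begin{theorem}\label{upper}
Let $q,r\ge0$ satisfy $r+2q=d-1$. Let $v:R_k\to R_k[2q]$ be a morphism in the derived category of $R_k\otimes_kR_k$ such that the induced morphism $v_M:M\to M[2q]$ is invertible in $\sCM(R)$ for every $M$. If $g\in R_k$ and $g(v\cap\omega)\in\HH_{D-2q}(U_k)$ is extendable, then $g\in\fa_r(R)$.
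\end{theorem}

\begin{proof}
Put $c=g(v\cap\omega)$, and choose $G$ and $\Gamma$ by Proposition \ref{dies}. Let $G_\C=G\otimes_{R_k}R$.

(i) For $M\in\CM(R)$ and $a\in\Ext^j_R(M,M)$, the functor $M\otimes^{\mathbf L}_{R_k}-:\Perf_\m R_k\to\Perf\C$ and the natural transformation $a$ induce a map
\[\langle-,a\rangle:\HH_i(\Perf_\m R_k)\to\Omega^{i-j}_\C.\]
This functor extends to a map from the localization sequence $\Perf_\m R_k\to\Perf R_k\to\Perf U_k$ to the sequence $\Db_\m(\mod R)\to\Db(\mod R)\to\Perf U$. By (H1) and (H2),
\begin{equation}\label{pairing}
\langle\partial c',a\rangle=\Res\bigl(c'\cdot\ch(M|_U,a)\bigr)\qquad\text{for }c'\in\HH_*(U_k).
\end{equation}
The action of $gv$ on the middle factor of $M\otimes^{\mathbf L}_{R_k}R_k\otimes^{\mathbf L}_{R_k}P$ may be regarded as an action on $P$ or as an action on $M$. Hence $\langle\partial c,a\rangle=\langle\partial\omega,gv_Ma\rangle$, and so
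\begin{equation}\label{pairing2}
\langle\partial c,a\rangle=\Res\bigl(\omega\cdot\ch(M|_U,gv_Ma)\bigr).
\end{equation}

(ii) Let $M\in\CM(R)$. Taking right $(\add G_\C)$-approximations $r$ times, we obtain an exact sequence
\[0\to M'\to G_{r-1}\to\cdots\to G_0\to M\to0\]
with $G_i\in\add G_\C$ and $M'\in\CM(R)$, which remains exact under $\Hom_R(G_\C,-)$. Let $\eta\in\Ext^r_R(M,M')$ be its class. For $r=0$ we take $M'=M$ and $\eta=1_M$.

Let $b:M'\to M$ be any homomorphism, and consider the right module $N=\Hom_R(G_\C,M)$ over $\Gamma\otimes_{R_k}R$. Applying $\Hom_R(G_\C,-)$ to the sequence and to $b$, we get a morphism $\beta:N\to N[r]$ whose restriction to $Ne=M$ is $b\eta$. Therefore $\langle-,b\eta\rangle$ is the composite
\[\HH_i(\Perf_\m R_k)\to\HH_i(\Perf_\m\Gamma)\xrightarrow{(N\otimes^{\mathbf L}_\Gamma-,\ \beta)_*}\Omega^{i-r}_\C.\]
By the choice of $G$, it follows that $\langle\partial c,b\eta\rangle=0$.

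(iii) Since $v_M$ is invertible, every morphism $\psi:M'[r]\to M[d-1]$ in $\sCM(R)$ has the form $v_Mb$. By (ii) and \eqref{pairing2}, we have $\Res(\omega\cdot\ch(M|_U,\psi\circ g\eta))=0$ for all $\psi$. Lemma \ref{duality} shows that $g\eta=0$ in $\sCM(R)$. Thus $g\cdot1_M$ factors through the fiber of $\eta$. This fiber is the complex $G_{r-1}\to\cdots\to G_0$, which belongs to $\gen{G_\C}{r}$.
\end{proof}

\section{Kodaira-Spencer maps}\label{section:lower}

In this section we prove that the elements of $\fa_r(R)$ annihilate certain cohomology classes on $U$. Fix $g\in\fa_r(R)$ and a module $G$ as in the definition of $\fa_r(R)$. Let $k$ be a field of definition over which $g$ and $G$ are defined.

\begin{lemma}\label{ghost}
Let $K\subseteq\C$ be a finitely generated extension of $k$, and let $\delta_1,\dots,\delta_r$ be derivations of $K$ over $k$. For $F\in\Db(\mod R_K)$ and $a\in\End(F)$, the components of
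\[g\,\iota_{\delta_1}\cdots\iota_{\delta_r}\ch(F|_{U_K},a)\]
in $H^i(U_K,\Omega^p)$ vanish for all $i>0$.
\end{lemma}

\begin{proof}
Extend each $\delta_j$ to $\C$, and then to a derivation of $R$ over $R_k$. The natural transformation $\kappa_{\delta_j}$ of $\Db(\mod R)$ induces one of $\sCM(R)$. It vanishes on $G$, since $G$ is extended from $R_k$. By induction on $r$, the composite $\kappa=\kappa_{\delta_1}\cdots\kappa_{\delta_r}$ vanishes on $\gen{G}{r}$. Hence $g\kappa$ vanishes on all of $\sCM(R)$, and by faithful flatness on $\sCM(R_K)$.

Consequently $g\kappa_Fa:F\to F[r]$ factors through a perfect complex. By the cyclic invariance in (H1), the class $\ch(F|_{U_K},g\kappa_Fa)$ is a restriction from $\HH_{-r}(R_K)$. As $X_K$ is affine, its components in positive cohomological degree are zero. By (H3), this is the class in the statement.
\end{proof}

To use the lemma we need endomorphisms with prescribed traces. They are supplied by the next proposition.

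\begin{proposition}\label{exists}
Let $K$ be a field of definition and $l\ge0$. Let $y\in H^p(Y_K,\Omega^p)$ be the image of a class in $H^p(Y_K,\Omega^p(\log E)(-E))$. Then there are $P\in\Perf Y_K$ and $a\in\End(P)$ such that the component of $\ch(P,a)$ in $H^p(Y_K,\Omega^p)$ is congruent to $y$ modulo $\m^lH^p(Y_K,\Omega^p)$.
\end{proposition}

\begin{proof}
We omit the subscript $K$. Put $Y_j=Y\otimes_RR/\m^j$. By the theorem on formal functions, we can choose $j$ such that the kernel of $H^p(Y,\Omega^p)\to H^p(Y,\Omega^p/\m^{j-1}\Omega^p)$ lies in $\m^lH^p(Y,\Omega^p)$. This map factors through $H^p(Y_j,\Omega^p_{Y_j})$. Regarding $y$ as an element of $\HH_0(Y)$, we are reduced to finding $(P,a)$ such that $\ch(P,a)$ and $y$ have the same image in $\HH_0(Y_j)$.

(i) Let $z$ be the coordinate on $\mathbb P^1$, and let $T$ be the localization of $R[z^{-1}]$ at $1+z^{-1}R[z^{-1}]$. It is a local ring, since $z^{-1}$ lies in its Jacobson radical and $T/(z^{-1})=R$. For a noetherian $R$-scheme $Z$, put $Z_T=Z\otimes_RT$, and let $\mathcal E(Z)$ be the kernel of $\Perf\mathbb P^1_Z\to\Perf Z_T$. The localization theorem \cite{TT} gives a natural exact sequence
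\[K_1(Z_T)\xrightarrow{\partial}K_0(\mathcal E(Z))\to K_0(\mathbb P^1_Z).\]
Each object of $\mathcal E(Z)$ is supported on the zero set of a monic polynomial in $R[z]$. Its direct image on $Z$ is therefore a perfect complex $P$, with an endomorphism $a$ given by $z$. The assignment $(P,a)\mapsto\ch(P,a)$ is a natural homomorphism $\tr:K_0(\mathcal E(Z))\to\HH_0(Z)$. The objects supported on $z=0$ form the category $\Nil\Perf Z$.

(ii) We apply pro-descent \cite[Theorem A]{KST} to the proper map $Y_T\to\Spec T$, which is an isomorphism outside $V(\m T)$. It says that
\[\{K_0(T,\m^jT)\}_j\to\{K_0(Y_T,(Y_j)_T)\}_j\]
is an isomorphism of pro-groups. The groups on the left are zero, because $T$ is local. Hence there is $j'\ge j$ such that the image of $K_1((Y_{j'})_T)$ in $K_1((Y_j)_T)$ is contained in the image of $K_1(Y_T)$.

(iii) The Du Bois complexes of $Y_{j'}$ are those of $E$, and $y$ maps to zero in $H^p(E,\DB^p_E)$ by \eqref{triE}. Proposition \ref{lifting} gives $\nu\in\tK_0(\Nil\Perf Y_{j'})$ with $\tr\nu=y|_{Y_{j'}}$. The class of $(P,a)$ in $K_0(\mathbb P^1_Z)$ is $[P]([\mathcal O]-[\mathcal O(-1)])$, so the reduced class $\nu$ maps to zero in $K_0(\mathbb P^1_{Y_{j'}})$. Thus $\nu=\partial\lambda'$ in $K_0(\mathcal E(Y_{j'}))$ for some $\lambda'\in K_1((Y_{j'})_T)$. By (ii), there is $\lambda\in K_1(Y_T)$ with the same image as $\lambda'$ in $K_1((Y_j)_T)$. An object $(P,a)$ of $\mathcal E(Y)$ with class $\partial\lambda$ has the required property.
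\end{proof}

\begin{theorem}\label{lower}
Let $g\in\fa_r(R)$ and $k$ be as above, and let $q\ge0$ satisfy $r+q\ge1$. Then $g$ annihilates the image of the restriction map
\[H^{r+q}(Y_k,\Omega^q(\log E)(-E))\to H^{r+q}(U_k,\Omega^q).\]
\end{theorem}

\begin{proof}
Let $y$ be a class in the source. Choose $\tau_1,\dots,\tau_r\in\C$ algebraically independent over $k$. Put $K=k(\tau_1,\dots,\tau_r)$, $\delta_j=\partial/\partial\tau_j$ and $\iota=\iota_{\delta_1}\cdots\iota_{\delta_r}$. The class
\[y'=y\wedge d\tau_1\wedge\dots\wedge d\tau_r\in H^{r+q}(Y_K,\Omega^{r+q}(\log E)(-E))\]
satisfies $\iota y'=y$. Let $H$ be the image of $H^{r+q}(Y_K,\Omega^q)$ in $H^{r+q}(U_K,\Omega^q)$. It is a finitely generated $R_K$-module.

Given $l$, take $(P,a)$ for $y'$ as in Proposition \ref{exists}. Lemma \ref{ghost} applies to $F=\mathbf R\pi_*P$, which agrees with $P$ on $U_K$. Since $\iota$ is $R_K$-linear and is defined on $Y_K$, we obtain $gy|_{U_K}\in\m^lH$. This holds for all $l$, so $gy|_{U_K}=0$. Finally, $H^{r+q}(U_k,\Omega^q)\to H^{r+q}(U_K,\Omega^q)$ is injective, because $R_k\to R_K$ is faithfully flat and the pullback of $\Omega^q_{U_k}$ is a direct summand of $\Omega^q_{U_K}$.
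\end{proof}

\section{Applications}\label{section:app}

\subsection{Rational Gorenstein singularities}\label{section:rational}

For forms of top degree the two bounds can be made to meet, since curves provide enough test objects.

\begin{proof}[Proof of Theorem \ref{main4}]
Let $g\in R$, and let $k$ be a large field of definition. We have $\Omega^D_{Y_k}=\omega_{Y_k/k}\otimes_k\Omega_k^{D-d}$. Hence $g$ annihilates $\omega_R/H^0(Y,\omega_Y)$ if and only if the form $g\omega$ is regular on $Y_k$. If this is the case, then $g\omega$ is extendable by \eqref{triX}, since $\Omega^D(\log E)(-E)=\Omega^D$. Theorem \ref{upper} with $q=0$ and $v=1$ gives $g\in\fa_{d-1}(R)$.

Conversely, let $g\in\fa_{d-1}(R)$, and suppose that $g\omega$ has a pole along a component $E_1$ of $E_k$. Embed the function field $K=k(E_1)$ in $\C$ over $k$. The generic point of $E_1$ defines a $K$-point $o$ of $E_K$. Choose an integral curve in $Y_K$ which is regular at $o$ and transversal to $E_K$ there, and let $C$ be its normalization. Then $C$ is a semilocal regular curve, finite over $X_K$. Let $\gamma:C\to Y_k$ be the natural map.

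The homomorphism $\mathcal O_{Y_k,E_1}\to\mathcal O_{C,o}$ preserves uniformizers and induces an isomorphism of residue fields. So it sends a generator of $\Omega^D$ to a generator of $\Omega^D$, and $\gamma^*(g\omega)$ has a pole at $o$. Let $y\in\mathcal O(C)$ generate the ideal of $o$, and let $0\ne\eta\in\Omega_K^{D-1}$. By the Chinese remainder theorem there is $a\in\mathcal O(C)$ such that
\[a\gamma^*(g\omega)-\frac{dy}{y}\wedge\eta\]
is regular on $C$.

Regard $F=\mathcal O(C)$ as an $R_K$-module with the endomorphism $a$. The functor $F\otimes^{\mathbf L}_{R_k}-$ factors through $\Perf C$. Hence $\Res(g\omega\cdot\ch(F|_{U_K},a))$ is the image of $a\gamma^*(g\omega)$ under the residue map of $C$, defined in the same way as $\Res$. That map kills the regular forms, and it sends $dy/y$ to $1$ because $\partial(dy/y)$ is the class of $\mathcal O(C)/(y)=K$. Therefore
\[\Res\bigl(g\omega\cdot\ch(F|_{U_K},a)\bigr)=\eta.\]
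Let $\delta_1,\dots,\delta_{d-1}$ be a basis of the derivations of $K$ over $k$, and apply $\iota_{\delta_1}\cdots\iota_{\delta_{d-1}}$ to this equation. The right side stays nonzero. The left side becomes zero by Lemma \ref{ghost}, since $\iota_{\delta_j}\omega=0$ and $\HH_{1-d}(U_K)=H^{d-1}(U_K,\mathcal O)$. This contradiction proves the formula for $\fa_{d-1}(R)$.

The last assertion follows from Lemma \ref{basic} and Kempf's criterion: a normal Cohen-Macaulay singularity is rational if and only if $H^0(Y,\omega_Y)=\omega_R$.
\end{proof}

\subsection{The microlocal $V$-filtration}\label{section:V}

Let $f$ be a nonzero function on a smooth variety $W$ over a field of characteristic zero. Let $\mathcal B=\bigoplus_{i\ge0}\mathcal O_W\,\partial_t^i$ be the direct image of the $\mathcal D$-module $\mathcal O_W$ along the graph of $f$, and put $F_q\mathcal B=\bigoplus_{i\le q}\mathcal O_W\,\partial_t^i$. The \emph{$V$-filtration} of Kashiwara and Malgrange is the unique exhaustive, decreasing, discrete, left continuous filtration $(V^\gamma)_{\gamma\in\Q}$ of $\mathcal B$ with the following properties:
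\begin{itemize}
\item each $V^\gamma$ is coherent over $\mathcal D_W[t,\partial_tt]$;
\item $\partial_tV^\gamma\subseteq V^{\gamma-1}$ and $tV^\gamma\subseteq V^{\gamma+1}$, the latter with equality for $\gamma>0$;
\item $\partial_tt-\gamma$ is nilpotent on $\operatorname{gr}_V^\gamma$.
\end{itemize}
One has $F_0\mathcal B\subseteq V^{>0}$.

\begin{definition}
For an integer $q\ge0$ and $0<\beta\le1$, let $\tV^{q+\beta}\subseteq\mathcal O_W$ be the ideal of coefficients of $\partial_t^q$ in elements of $F_q\mathcal B\cap V^\beta$. Put $\tV^\gamma=\mathcal O_W$ for $\gamma\le0$, and $\tV^{>\gamma}=\tV^{\gamma+\epsilon}$ for small $\epsilon>0$.
\end{definition}

This is the microlocal $V$-filtration; see \cite{MP,Sai16}. Suppose that $f$ is as in Theorem \ref{main2}. We use the following facts, which hold locally at the origin.
\begin{enumerate}[(V1)]
\item $\tV^\gamma$ is the unit ideal if and only if $\gamma\le\alpha_f$. The jumps of the induced filtration on the Milnor algebra are the spectral numbers of $f$. If $f$ is homogeneous of degree $e$, the image of $\tV^\gamma$ in the Milnor algebra is spanned by the forms of degree at least $e\gamma-n$ \cite{Sai16}.
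\item For a new variable $w$ one has $\tV^{\gamma+1/2}(f+w^2)+(w)=\tV^\gamma(f)+(w)$. This is a case of the Thom-Sebastiani theorem of \cite{MSS}.
\end{enumerate}

Let $k\subseteq\C$ be a finitely generated field containing the coefficients of $f$. Write $k=\Q(B)$ with $B$ a smooth affine variety over $\Q$ on which these coefficients are regular. Then $f$ is a function on $W=\mathbb A^n\times B$, as well as on $\mathbb A^n_k$ and on $\mathbb A^n_\C$.

The three $V$-filtrations correspond to each other. By uniqueness, the $V$-filtration commutes with extension of the base field. Moreover, let $V^\gamma$ be the filtration for $\mathbb A^n_k$ and let $\delta$ be a derivation of $k$. Then $V^\gamma+\delta V^\gamma$ has the three properties above, so $\delta V^\gamma\subseteq V^\gamma$. By uniqueness again, $V^\gamma$ is the localization of the filtration for $W$ at the generic point of $B$. We therefore use the same symbol $\tV^\gamma$ in all three cases, and also for the images in $R_k$ and $R$.

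For the rest of this subsection assume $d=n-1\ge3$, and let $k$ be a field of definition containing the coefficients of $f$. Put $A=k[x_1,\dots,x_n]_{(x_1,\dots,x_n)}$, so that $R_k=A/(f)$ and $\Omega^1_A$ is free of rank $N=D+1$. Let $J_k\subseteq R_k$ be the ideal generated by the coefficients of $df\in\Omega^1_A$. Then $J_kR=J$. For $1\le q\le d-2$ consider the complex
\[C_q=\bigl(\Omega_A^{N-q}\otimes R_k\xrightarrow{df\wedge}\cdots\xrightarrow{df\wedge}\Omega^N_A\otimes R_k\bigr)\]
in degrees $0,\dots,q$. On $U_k$ it is a resolution of $\Omega^{D-q}_{U_k}$. We define
\[c_q\in H^q(U_k,\Omega^{D-q})\]
to be the class of the generator $df\wedge\omega$ of its last term.

\begin{lemma}\label{cq}
\begin{enumerate}[{\rm(1)}]
\item The annihilator of $c_q$ in $R_k$ is $J_k$.
\item There is a morphism $v$ satisfying the hypothesis of Theorem \ref{upper} such that $v\cap\omega=c_q$.
\end{enumerate}
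\end{lemma}

\begin{proof}
(1) We have $H^q(C_q)\cong R_k/J_k$. The restriction $H^q(C_q)\to H^q(U_k,C_q)$ is injective, because $H^q_\m(C_q)=0$ for $q<d=\operatorname{depth}R_k$.

(2) Resolve $R_k$ by the Koszul algebra $A[\xi]$, in which $\xi$ has boundary $f$. The derivation $\partial/\partial\xi$ defines a morphism of bimodules $u:R_k\to R_k[2]$. For an $R$-module $M$, the morphism $u_M$ is the Eisenbud operator \cite{Eis}, which is invertible in $\sCM(R)$.

The algebra of differential forms of $A[\xi]$ is quasi-isomorphic to $\bigoplus_pL^p[p]$, where
\[L^p=\bigl(R_k\xrightarrow{df\wedge}\Omega^1_A\otimes R_k\to\cdots\to\Omega^p_A\otimes R_k\bigr)\]
lies in degrees $-p,\dots,0$, and the term in degree $-i$ is the coefficient of $(d\xi)^i/i!$. By (H3), the cap product with $u$ is the map $L^p\to L^{p-1}[1]$ which forgets the last term. On $U_k$ this is the connecting map of the exact sequence
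\[0\to\Omega^{p-1}_{U_k}\xrightarrow{df\wedge}\Omega^p_A\otimes\mathcal O_{U_k}\to\Omega^p_{U_k}\to0.\]
Splicing these sequences for $p=D-q+1,\dots,D$ gives the resolution $C_q|_{U_k}$. Hence $u^q\cap\omega=c_q$, and we take $v=u^q$.
\end{proof}

\begin{lemma}\label{hodge}
Let $1\le q\le d-2$ and $g\in R_k$.
\begin{enumerate}[{\rm(1)}]
\item If $g\in\tV^{>q+1}$, then $gc_q$ is extendable.
\item If $gc_q$ is the restriction of a class in $H^q(Y_k,\Omega^{D-q}(\log E))$, then $g\in J_k+\tV^{q+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $R_k$ is the local ring of the hypersurface $\mathcal X=\{f=0\}\subseteq W$ at the generic point of $Z=\{0\}\times B$. After shrinking $W$ around this point, we may assume that $\mathcal U=\mathcal X\setminus Z$ is smooth and that $\pi$ spreads out to a log resolution $\mathcal Y\to\mathcal X$ which is an isomorphism over $\mathcal U$. Let $j:\mathcal U\to\mathcal X$ be the inclusion, and put $p=D-q$. By Lemma \ref{cq}(1), it suffices to prove two statements about subsheaves of $\mathbf R^qj_*\Omega^p_{\mathcal U}$:
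\begin{enumerate}[(a)]
\item the image of $\mathcal H^q(\DB^p_{\mathcal X})$ contains $\tV^{>q+1}c_q$;
\item the image of $\mathbf R^q\pi_*\Omega^p_{\mathcal Y}(\log E)$ is contained in $\tV^{q+1}c_q$.
\end{enumerate}
These can be checked after base change from $\Q$ to $\C$. So in the rest of the proof $W$ is a smooth complex variety of dimension $N$, and forms are taken over $\C$.

Consider the $\mathcal D_W$-modules
\[\mathcal K=\operatorname{Ker}(\partial_t:\operatorname{gr}^1_V\to\operatorname{gr}^0_V),\qquad\mathcal M=\operatorname{Coker}(t:\operatorname{gr}^0_V\to\operatorname{gr}^1_V)\]
with the filtrations induced by $F_\bullet\mathcal B\cap V^1$. Up to a shift of the filtration, they underlie the mixed Hodge module $\Q^H_{\mathcal X}[D]$ and its dual \cite{Sai90}. For $\mathcal N=\mathcal K$ or $\mathcal M$, let
\[C(\mathcal N)=\bigl(\Omega_W^{N-q}\otimes\operatorname{gr}^F_0\mathcal N\to\cdots\to\Omega_W^N\otimes\operatorname{gr}^F_q\mathcal N\bigr)\]
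be the indicated graded piece of the de Rham complex, placed in degrees $0,\dots,q$. Saito's comparison with the Du Bois complex \cite{Sai00} and the compatibility of graded de Rham complexes with duality \cite[Section 2.4]{Sai88} give
\[C(\mathcal K)\cong\DB^p_{\mathcal X},\qquad C(\mathcal M)\cong\mathbf R\mathcal Hom(\DB^q_{\mathcal X},\omega_{\mathcal X}).\]
Away from $Z$ we have $\mathcal K=\mathcal M=\operatorname{gr}^1_V$, and the coefficient of $\partial_t^i$ identifies $\operatorname{gr}^F_i\operatorname{gr}^1_V$ with $\mathcal O_{\mathcal U}$. There both complexes become $C_q$, and the two isomorphisms become, up to nonzero constants, the resolution $\Omega^p_{\mathcal U}\simeq C_q|_{\mathcal U}$. Thus a section of $F_q\mathcal K$ or $F_q\mathcal M$, represented by an element with leading term $g\partial_t^q$, gives a section of $\mathcal H^qC(\mathcal N)$ that restricts to $gc_q$.

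(a) Let $g$ be a local section of $\tV^{>q+1}$. There is an element of $F_{q+1}\mathcal B\cap V^{>0}$ with leading term $g\partial_t^{q+1}$. Since $F_0\mathcal B\subseteq V^{>0}$, we may drop its constant term and write it as $\partial_tm$, where $m\in F_q\mathcal B$ has leading term $g\partial_t^q$. The map $\partial_t:\operatorname{gr}^\gamma_V\to\operatorname{gr}^{\gamma-1}_V$ is injective for $\gamma\ne1$. Hence $\partial_tm\in V^{>0}$ implies that $m\in V^1$ and that the class of $m$ lies in $F_q\mathcal K$. This proves (a).

(b) The sheaf $\mathcal H^qC(\mathcal M)$ is generated by the classes of elements of $F_q\mathcal B\cap V^1$. Its image in $\mathbf R^qj_*\Omega^p_{\mathcal U}$ is therefore $\tV^{q+1}c_q$. Dualizing the triangle \eqref{triX} for $\mathcal X$ and $q$-forms, we get a triangle
\[\mathbf R\mathcal Hom(\Omega^q_Z,\omega_{\mathcal X})\to C(\mathcal M)\to\mathbf R\pi_*\Omega^p_{\mathcal Y}(\log E)\to.\]
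As $Z$ is smooth of codimension $d$ in $\mathcal X$, the first term is concentrated in degree $d>q+1$. So $\mathcal H^qC(\mathcal M)$ maps onto $\mathbf R^q\pi_*\Omega^p_{\mathcal Y}(\log E)$, and (b) follows.
\end{proof}

\subsection{Hypersurfaces}

We are ready to prove the remaining results of the introduction.

\begin{proof}[Proof of Theorem \ref{main2}]
(i) Let $(\varphi,\psi)$ be a matrix factorization of $f$, and let $\delta$ be any derivation of the polynomial ring. Differentiating $\varphi\psi=\psi\varphi=f$ shows that $(\delta\varphi,\delta\psi)$ is a null-homotopy of multiplication by $\delta(f)$. Thus $J\subseteq\fa_0(R)\subseteq\fa_r(R)$.

(ii) Let $R^\sharp$ be the local ring at the origin of $\{f+w^2=0\}$, so that $R=R^\sharp/(w)$. Restriction and derived extension of scalars are $R^\sharp$-linear triangle functors between $\sCM(R)$ and $\sCM(R^\sharp)$. Both composites send an object $M$ to $M\oplus M[1]$; see \cite{Kno}. By Lemma \ref{basic}, the ideal $\fa_r(R^\sharp)$ is the preimage of $\fa_r(R)$. By (V2), the same is true of the other two ideals in the theorem. Hence the theorem for $f$ is equivalent to the theorem for $f+w^2$.

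Adding squares, we may therefore assume that $n-r=2q+2$ with $q\ge1$. Then
\[r+2q=d-1,\qquad 1\le q\le d-2,\qquad (n-r)/2=q+1.\]

(iii) Let $k$ be a field of definition and let $g\in\tV^{>q+1}\subseteq R_k$. By Lemma \ref{hodge}(1), the class $gc_q$ is extendable. Lemma \ref{cq}(2) and Theorem \ref{upper} give $g\in\fa_r(R)$. Together with (i), this proves the first inclusion.

(iv) Let $g\in\fa_r(R)$, and choose $k$ as in Section \ref{section:lower}. The bundles $\mathcal F=\Omega_{Y_k}^{D-q}(\log E)$ and $\mathcal F'=\Omega^q_{Y_k}(\log E)(-E)$ are dual with respect to the canonical bundle $\Omega^D_{Y_k}$. By duality with supports \cite[p.~188]{Lip1}, the cup product
\[H^{q+1}_E(Y_k,\mathcal F)\times H^{r+q}(Y_k,\mathcal F')\to H^d_E(Y_k,\Omega^D)\]
identifies the first factor with the Matlis dual of the second. Let $\partial:H^q(U_k,\mathcal F)\to H^{q+1}_E(Y_k,\mathcal F)$ be the connecting map. For every $y$ in the second factor, Theorem \ref{lower} gives
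\[\partial(gc_q)\cdot y=\partial(c_q\cdot gy|_{U_k})=0.\]
Hence $\partial(gc_q)=0$, so $gc_q$ is a restriction from $H^q(Y_k,\mathcal F)$. Lemma \ref{hodge}(2) now yields $g\in J+\tV^{q+1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main3}]
For a Gorenstein ring, $\ca(R)$ is the annihilator of $\sCM(R)$; see \cite{Ese}. So the inclusions are the case $r=0$ of Theorem \ref{main2}. Since $J$ contains the Jacobian ideal, the two bounds agree by (V1) when $n/2$ is not a spectral number.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By finite determinacy we may assume that $f$ is a polynomial. The completion functor on stable categories is fully faithful and dense up to direct summands \cite[Appendix A]{KMV}, so it preserves the dimension. Thus we may replace $R$ by the local ring of Theorem \ref{main2}.

If $r>n-2\alpha_f$, then $\tV^{>(n-r)/2}$ is the unit ideal by (V1), and $\tridim\sCM(R)\le r-1$. If $0\le r<n-2\alpha_f$, then both $\tV^{(n-r)/2}$ and $J$ are contained in $\m$, and $\tridim\sCM(R)\ge r$. Consequently
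\[\lceil n-2\alpha_f\rceil-1\le\tridim\sCM(R)\le\lfloor n-2\alpha_f\rfloor.\]
This proves the inequalities, and the equality when $2\alpha_f$ is not an integer.

It remains to treat $\alpha_f\in\{1/2,1\}$. Adding a square raises $\alpha_f$ by $1/2$ and changes neither $n-2\alpha_f$ nor the stable dimension. So assume $\alpha_f=1$. Then $n\ge2$, and for $n=2$ the upper bound is $0$. For $n\ge3$ the singularity is not rational, since rationality is equivalent to $\alpha_f>1$ by \cite{Sai93}. Theorem \ref{main4} gives $\tridim\sCM(R)\ge d-1=n-2$, as required.
\end{proof}

We finish with two examples.

\begin{example}
For $f=x_1^{a_1}+\dots+x_n^{a_n}$ with all $a_i\ge2$, one has $\alpha_f=\sum_i1/a_i$. Therefore
\[\tridim\sCM(R)=\Bigl\lfloor\,\sum_{i=1}^n\Bigl(1-\frac2{a_i}\Bigr)\Bigr\rfloor\]
whenever the sum is not an integer or $\sum_i1/a_i\le1$. In particular, for a fixed $n$ the stable dimension takes each of the values $0,1,\dots,n-1$: take some of the $a_i$ equal to $2$ and the others large. By Theorem \ref{main1}, no isolated hypersurface singularity in $n$ variables has a larger stable dimension.
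\end{example}

\begin{example}
Let $f$ be a form of degree $e\ge3$ defining a smooth projective hypersurface. Put $\sigma=n(e-2)$, the socle degree of its Milnor algebra. By Corollary \ref{main3} and (V1), every form of degree greater than $\sigma/2$ annihilates $\sCM(R)$, while a form of degree less than $\sigma/2$ does so only if it belongs to $J$. Write $(\partial f)$ for the Jacobian ideal. If $\sigma$ is odd and the coefficients of $f$ are algebraic numbers, then
\[\ca(R)=(\partial f)+\m^{(\sigma+1)/2}.\]
If instead the coefficients of $f$ are algebraically independent over $\Q$ and $\sigma\ge2e$, then
\[\ca(R)=(\partial f)+\m^e.\]
So the cohomology annihilator of a complex singularity depends on the arithmetic nature of its equation.
\end{example}

\begin{thebibliography}{99}
\bibitem{AAITY} T. Aihara, T. Araya, O. Iyama, R. Takahashi, M. Yoshiwaki, \emph{Dimensions of triangulated categories with respect to subcategories}, J. Algebra 399 (2014).
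\bibitem{Aus1} M. Auslander, \emph{Functors and morphisms determined by objects}, Representation theory of algebras (Philadelphia, 1976), Dekker, 1978.
\bibitem{Aus2} M. Auslander, \emph{Rational singularities and almost split sequences}, Trans. Amer. Math. Soc. 293 (1986).
\bibitem{AB} M. Auslander, R.-O. Buchweitz, \emph{The homological theory of maximal Cohen-Macaulay approximations}, M\'em. Soc. Math. France 38 (1989).
\bibitem{BFK} M. Ballard, D. Favero, L. Katzarkov, \emph{Orlov spectra: bounds and gaps}, Invent. Math. 189 (2012).
\bibitem{Bar} C. Barwick, \emph{On exact $\infty$-categories and the theorem of the heart}, Compos. Math. 151 (2015).
\bibitem{BW} M. K. Brown, M. E. Walker, \emph{Standard conjecture D for matrix factorizations}, Adv. Math. 366 (2020).
\bibitem{Buc} R.-O. Buchweitz, \emph{Maximal Cohen-Macaulay modules and Tate cohomology}, Math. Surveys Monogr. 262, Amer. Math. Soc., 2021.
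\bibitem{BGS} R.-O. Buchweitz, G.-M. Greuel, F.-O. Schreyer, \emph{Cohen-Macaulay modules on hypersurface singularities II}, Invent. Math. 88 (1987).
\bibitem{BvS} R.-O. Buchweitz, D. van Straten, \emph{An index theorem for modules on a hypersurface singularity}, Mosc. Math. J. 12 (2012).
\bibitem{CHSW} G. Corti\~nas, C. Haesemeyer, M. Schlichting, C. Weibel, \emph{Cyclic homology, cdh-cohomology and negative $K$-theory}, Ann. of Math. 167 (2008).
\bibitem{CHWW} G. Corti\~nas, C. Haesemeyer, M. E. Walker, C. Weibel, \emph{Bass' $NK$ groups and cdh-fibrant Hochschild homology}, Invent. Math. 181 (2010).
\bibitem{CHW} G. Corti\~nas, C. Haesemeyer, C. Weibel, \emph{$K$-regularity, cdh-fibrant Hochschild homology, and a conjecture of Vorst}, J. Amer. Math. Soc. 21 (2008).
\bibitem{DT} H. Dao, R. Takahashi, \emph{Upper bounds for dimensions of singularity categories}, C. R. Math. Acad. Sci. Paris 353 (2015).
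\bibitem{DB} Ph. Du Bois, \emph{Complexe de de Rham filtr\'e d'une vari\'et\'e singuli\`ere}, Bull. Soc. Math. France 109 (1981).
\bibitem{Eis} D. Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. 260 (1980).
\bibitem{EL} A. Elagin, V. A. Lunts, \emph{Three notions of dimension for triangulated categories}, J. Algebra 569 (2021).
\bibitem{Ese} \"O. Esentepe, \emph{The cohomology annihilator of a curve singularity}, J. Algebra 541 (2020).
\bibitem{GG} M. Green, P. Griffiths, \emph{On the tangent space to the space of algebraic cycles on a smooth algebraic variety}, Ann. of Math. Stud. 157, Princeton Univ. Press, 2005.
\bibitem{Hae} C. Haesemeyer, \emph{Descent properties of homotopy $K$-theory}, Duke Math. J. 125 (2004).
\bibitem{Her} J. Herzog, \emph{Ringe mit nur endlich vielen Isomorphieklassen von maximalen, unzerlegbaren Cohen-Macaulay-Moduln}, Math. Ann. 233 (1978).
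\bibitem{IT} S. B. Iyengar, R. Takahashi, \emph{Annihilation of cohomology and strong generation of module categories}, Int. Math. Res. Not. (2016).
\bibitem{Kel} B. Keller, \emph{On the cyclic homology of exact categories}, J. Pure Appl. Algebra 136 (1999); \emph{On the cyclic homology of ringed spaces and schemes}, Doc. Math. 3 (1998).
\bibitem{KMV} B. Keller, D. Murfet, M. Van den Bergh, \emph{On two examples by Iyama and Yoshino}, Compos. Math. 147 (2011).
\bibitem{KST} M. Kerz, F. Strunk, G. Tamme, \emph{Algebraic $K$-theory and descent for blow-ups}, Invent. Math. 211 (2018).
\bibitem{Kno} H. Kn\"orrer, \emph{Cohen-Macaulay modules on hypersurface singularities I}, Invent. Math. 88 (1987).
\bibitem{Lip1} J. Lipman, \emph{Desingularization of two-dimensional schemes}, Ann. of Math. 107 (1978).
\bibitem{Lip2} J. Lipman, \emph{Dualizing sheaves, differentials and residues on algebraic varieties}, Ast\'erisque 117 (1984).
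\bibitem{Lod} J.-L. Loday, \emph{Cyclic homology}, second edition, Springer, 1998.
\bibitem{MSS} L. Maxim, M. Saito, J. Sch\"urmann, \emph{Thom-Sebastiani theorems for filtered $\mathcal D$-modules and for multiplier ideals}, Int. Math. Res. Not. (2020).
\bibitem{Mum} D. Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. 9 (1969).
\bibitem{MP} M. Musta\c t\u a, M. Popa, \emph{Hodge ideals for $\mathbb Q$-divisors, $V$-filtration, and minimal exponent}, Forum Math. Sigma 8 (2020).
\bibitem{Opp} S. Oppermann, \emph{Lower bounds for Auslander's representation dimension}, Duke Math. J. 148 (2009).
\bibitem{Orl} D. Orlov, \emph{Remarks on generators and dimensions of triangulated categories}, Mosc. Math. J. 9 (2009).
\bibitem{Qui} D. Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. 341, Springer, 1973.
\bibitem{Rou} R. Rouquier, \emph{Dimensions of triangulated categories}, J. K-Theory 1 (2008).
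\bibitem{Sai88} M. Saito, \emph{Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. 24 (1988).
\bibitem{Sai90} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990).
\bibitem{Sai93} M. Saito, \emph{On $b$-function, spectrum and rational singularity}, Math. Ann. 295 (1993).
\bibitem{Sai00} M. Saito, \emph{Mixed Hodge complexes on algebraic varieties}, Math. Ann. 316 (2000).
\bibitem{Sai16} M. Saito, \emph{Hodge ideals and microlocal $V$-filtration}, arXiv:1612.08667.
\bibitem{Ste} J. H. M. Steenbrink, \emph{Vanishing theorems on singular spaces}, Ast\'erisque 130 (1985).
\bibitem{TT} R. W. Thomason, T. Trobaugh, \emph{Higher algebraic $K$-theory of schemes and of derived categories}, The Grothendieck Festschrift III, Birkh\"auser, 1990.
\end{thebibliography}

\end{document}
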